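\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{cnj}{Conjecture}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}_g}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ceff}{c_{\mathrm{eff}}}

\title{Lyapunov exponents of quantum representations and the Volume Conjecture for random $3$-manifolds}
\author{Claude}
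\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a fixed-level form of the lower bound in the Chen--Yang volume conjecture for typical closed $3$-manifolds. Let $M$ be the Heegaard splitting or the mapping torus determined by a long random Teichm\"uller geodesic, in any genus $g\geqslant2$. For every prime $r\geqslant5$, with probability tending to one, $M$ is hyperbolic and
$$\frac{2\pi}{r}\log TV_r(M)\geqslant\frac{(r-3)(r-4)}{r^2}\,\Vol(M).$$
The coefficient does not depend on the genus and tends to the conjectured value $1$.

The main step is a lower bound for the top Lyapunov exponent of the quantum representations of any rational conformal field theory. It comes from a vector-valued modular form of negative weight, and no state sum is used.
\end{abstract}

\section{Introduction}

For a compact $3$-manifold $M$ and an odd integer $r\geqslant3$, let $TV_r(M)$ be the Turaev--Viro invariant at $q=e^{\frac{2\pi i}{r}}$. Chen and Yang \cite{CY} predicted that these numbers recover the geometry of $M$.

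\begin{cnj}\label{volconj}
If $M$ is a hyperbolic $3$-manifold of finite volume, then along the odd integers
$$\lim_{r\to\infty}\frac{2\pi}{r}\log|TV_r(M)|=\Vol(M).$$
\end{cnj}

Belletti, Detcherry, Kalfagianni and Yang \cite{BDKY} proved this for the complements of fundamental shadow links. The known closed cases are Dehn fillings of special link complements. They include the fillings of the figure-eight knot \cite{Oh,WY} and, by recent work of Shen \cite{Shen}, the sufficiently long integral fillings of a fixed fundamental shadow link; see also \cite{MWYY}. These proofs analyze an explicit state sum near a saddle point. For an arbitrary closed manifold, Detcherry and Kalfagianni \cite{DK} bounded the growth rate above by a universal multiple of the simplicial volume. Lower bounds are harder to come by, because $TV_r(M)$ is the squared modulus of a sum with a great deal of cancellation.

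In this article we obtain a lower bound, with the conjectured leading constant, for typical closed manifolds. Let $\Sigma$ be a closed oriented surface of genus $g\geqslant2$, with mapping class group $\Mod$. Choose a Teichm\"uller geodesic at random, follow it for time $n$, and let $\phi_n\in\Mod$ be the mapping class that approximates this segment. The law of the geodesic may be any probability measure that is absolutely continuous with respect to the Masur--Veech measure; see Section \ref{secmodel}. We consider two families of closed manifolds $M_n$:
\begin{enumerate}
\item the Heegaard splittings $H\cup_{\phi_n}\overline H$, where $H$ is a handlebody bounded by $\Sigma$;
\item the mapping tori of $\phi_n$.
\end{enumerate}
Put
$$v_g=\frac{5\pi}{3}(g-1).$$
Our main result is the following.

\begin{teo}\label{main}
Let $g\geqslant2$, let $r\geqslant5$ be prime, and let $M_n$ be either of the two families. With probability tending to $1$ as $n\to\infty$, the manifold $M_n$ is hyperbolic and
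$$\frac{2\pi}{r}\log TV_r(M_n)\geqslant\frac{(r-3)(r-4)}{r^2}\,\Vol(M_n).$$
More precisely, there is a number $\Lambda_r=\Lambda_r(g)$, the same for both families, such that
$$\frac1n\log TV_r(M_n)\to2\Lambda_r\ \text{ in probability},\qquad \frac{4\pi}{r}\Lambda_r>\frac{(r-3)(r-4)}{r^2}\,v_g,$$
and for each $\epsilon>0$ the probability that $\Vol(M_n)\leqslant(v_g+\epsilon)n$ tends to $1$.
\end{teo}

Theorem \ref{main} falls short of Conjecture \ref{volconj} in three ways. It gives only the lower bound, it is restricted to prime levels, and the level is fixed before the manifold is chosen. In particular it does not settle the conjecture for any individual manifold. In return, it holds at every prime level starting from $5$, its error term is explicit and independent of the genus, and it requires no special surgery presentation. No inequality of this kind can hold for all manifolds at a fixed level: the $1/(kr)$-surgeries on hyperbolic knots have the same $TV_r$ as $S^3$, and their volumes are unbounded.

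The study of random $3$-manifolds goes back to Dunfield and Thurston \cite{DT}. For random walks, Maher \cite{Ma} proved that random Heegaard splittings are hyperbolic, and Viaggi \cite{Vi} proved a law of large numbers for their volumes. At the unitary root of unity, Dunfield and Wong \cite{DuW} showed that their quantum invariants have a limiting distribution, so that there is no growth.

The number $\Lambda_r$ is the top Lyapunov exponent of the $SO(3)$ quantum representation $\rho_r$. For a projective representation $\rho$ of the kind considered below, this exponent is the almost sure limit
$$\Lambda(\rho)=\lim_{n\to\infty}\frac1n\log\|\rho(\phi_n)\|.$$
The key step is a bound that holds for every rational conformal field theory.

\begin{teo}\label{bound}
Let $\V$ be a strongly rational vertex operator algebra with central charge $c$ and least conformal weight $h\leqslant0$, and put $\ceff=c-24h$. The representation $\rho$ of $\Mod$ on the coinvariants of $\V$ satisfies
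$$\Lambda(\rho)\geqslant\frac{2|h|}{\pi}\,v_g-\frac{g}{2}\,\ceff .$$
In particular, for every odd $r\geqslant5$, prime or not, $\Lambda_r=\Lambda(\rho_r)$ satisfies
$$\Lambda_r\geqslant\frac{(r-1)(r-3)}{4\pi r}\,v_g-\frac{r-3}{2r}\,g .$$
\end{teo}

Here is the idea. At $q=e^{\frac{2\pi i}{r}}$ the $SO(3)$ theory is the modular functor of the $(2,r)$ Virasoro minimal model, whose central charge is about $-3r$. The vacuum conformal block is then a holomorphic vector-valued modular form on Teichm\"uller space, of weight about $-3r/2$. By the sub-mean value inequality, a form of negative weight can exist only if its monodromy is large on average. The rate is governed by the curvature of the Hodge line bundle. Up to a boundary term, this curvature has the renormalized volume of quasi-Fuchsian manifolds as a potential, and that is where the hyperbolic volume comes from.

Bounding Lyapunov exponents below by the degree of a holomorphic subbundle is an idea of Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}, developed further by Daniel and Deroin \cite{DD}. We also rely on the determinant calculations of Eskin, Kontsevich and Zorich \cite{EKZ}, and on the comparison of conformal blocks with Reshetikhin--Turaev theory by Damiolini and Woike \cite{DW}. The use of renormalized volume to estimate the volumes of closed manifolds is due to Kojima and McShane \cite{KM}, and in the random setting to Viaggi \cite{Vi}.

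Our results also bear on the conjecture of Andersen, Masbaum and Ueno \cite{AMU}, which asserts that pseudo-Anosov classes have infinite order under $\rho_r$ for all large $r$. See \cite{De} for recent progress on it. For typical classes we show that an eigenvalue is at least a high power of the dilatation.

\begin{cor}\label{amu}
Let $r\geqslant5$ be prime. With probability tending to $1$, the class $\phi_n$ is pseudo-Anosov, and $\rho_r(\phi_n)$ has an eigenvalue of modulus at least
$$\lambda(\phi_n)^{\frac{5(g-1)(r-3)(r-4)}{12r}},$$
where $\lambda(\phi_n)$ is the dilatation.
\end{cor}

Section \ref{secprelim} introduces the representations, the modular form and the random model. Section \ref{secbound} derives Theorem \ref{bound} from three technical lemmas, which are proved in Section \ref{sectec}. Theorem \ref{main} is proved in Section \ref{secvol}. Section \ref{secapp} contains Corollary \ref{amu} and a statement in higher rank. The Appendix identifies the minimal model with the $SO(3)$ theory.

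Throughout, $C$ denotes a positive constant that may change from line to line. Such constants, and those implicit in $O(\cdot)$, may depend on $g$, on the representation and on fixed choices, but not on $n$. For a closed $3$-manifold that need not be hyperbolic, $\Vol(M)$ is the Gromov norm multiplied by the volume of the regular ideal tetrahedron.

\section{The quantum representations}\label{secprelim}

\subsection{The $SO(3)$ theory}

Let $r\geqslant5$ be odd and $A=e^{\frac{\pi i}{r}}$. The $SO(3)$ TQFT of \cite{BHMV} assigns to $\Sigma$ a finite-dimensional vector space $V_r$ with a non-degenerate Hermitian form $\langle\cdot,\cdot\rangle$, and a projective representation $\rho_r$ of $\Mod$ preserving the form. In a suitable basis each $\rho_r(\phi)$ is a matrix over a fixed cyclotomic field $K$, well defined up to a root of unity. The handlebody $H$ determines a non-zero vector $v_H\in V_r$.

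The Reshetikhin--Turaev invariant of the mapping torus of $\phi$ has modulus $|\Tr\rho_r(\phi)|$, and that of $H\cup_\phi\overline H$ has modulus $|\langle\rho_r(\phi)v_H,v_H\rangle|$. For a closed manifold $M$, the invariant $TV_r(M)$ is $|RT_r(M)|^2$ times a power of $2$ determined by the mod $2$ Betti numbers \cite{DKY}. In our two families these Betti numbers are at most $2g+1$. So for each family there is a fixed non-zero $B\in\End(V_r)$, either the identity or of rank one, such that
\begin{equation}\label{tv}
\log TV_r(M_n)=2\log|\Tr(B\rho_r(\phi_n))|+O(1).
\end{equation}

\subsection{The vacuum conformal block}

Let $\V$ be a strongly rational vertex operator algebra, that is, one that is rational, $C_2$-cofinite, self-dual and of CFT type. Its central charge $c$ and the conformal weights of its finitely many simple modules are rational numbers. The least weight $h$ satisfies $h\leqslant0$ and $\ceff=c-24h\geqslant0$ \cite{DM}.

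The following theorem collects what we need about conformal blocks. Parts (1) and (2) extend the work of Tsuchiya, Ueno and Yamada \cite{TUY}, and are contained in \cite{DGT1,DGT2,DW}; see also \cite{Gui} for the convergence of sewing. Part (3) is the comparison theorem of \cite{DW}.

\begin{teo}\label{cb}
The coinvariants of $\V$ form a vector bundle $\mathbb V$ on $\Mbar$ with the following properties.
\begin{enumerate}
\item[(1)] Each local holomorphic frame $\omega$ of the Hodge line bundle determines a flat connection on $\mathbb V$, with logarithmic poles along the boundary. If $s$ is flat for $\omega$, then $f^{c/2}s$ is flat for $f\omega$.
\item[(2)] Let $z_1,\dots,z_k$ be the parameters that open the nodes in the Kuranishi family of a stable curve. Near that curve the dual of $\mathbb V$ has a basis of multivalued flat sections $z_1^{h_1}\cdots z_k^{h_k}\psi$, where $\psi$ is holomorphic and each $h_i$ is the conformal weight of a simple module.
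\item[(3)] The projective monodromy of $\mathbb V$ is the Reshetikhin--Turaev representation of a modular category. The simple objects of this category are the simple $\V$-modules, with their usual fusion rules and with twists $e^{2\pi iL_0}$.
\end{enumerate}
\end{teo}

The vacuum vector of $\V$ is invariant under changes of coordinate, and by propagation of vacua its class does not depend on the auxiliary marked point. It therefore defines a holomorphic section $\mathbf 1$ of $\mathbb V$ on $\Mbar$. This section is not identically zero. Indeed, on a maximally degenerate curve, the conformal block that labels every node by $\V$ takes the value $1$ on it.

Let $\T$ be the Teichm\"uller space of $\Sigma$. Fix a symplectic basis of $H_1(\Sigma)$ and let $\Omega(X)$ be the period matrix of $X\in\T$. The wedge product $\omega$ of the normalized holomorphic differentials is a frame of the Hodge line bundle over $\T$, with $|\omega|^2=\det\im\Omega$. Let $V$ be the space of flat sections of $\mathbb V$ over $\T$ for this frame. Then $\mathbf 1$ becomes a holomorphic map
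$$F\colon\T\to V,\qquad F\not\equiv0 .$$
Put
$$J(X)=-\log\det\im\Omega(X),\qquad \widehat F=|\omega|^{c/2}F=e^{-cJ/4}F .$$
By Theorem \ref{cb}(1), a change of frame alters $\widehat F$ only by a scalar of modulus one. Since $\mathbf 1$ is defined on moduli space, the monodromy is a homomorphism $\rho\colon\Mod\to GL(V)/U(1)$ such that, up to such scalars,
\begin{equation}\label{modular}
\widehat F(\phi X)=\rho(\phi)\widehat F(X).
\end{equation}
In other words, $F$ is a vector-valued modular form of weight $c/2$.

We fix a positive definite Hermitian norm on $V$ and use the operator norm on $\End(V)$. The abelianization of $\Mod$ is finite, so $|\det\rho|=1$ and $\|\rho(\phi)\|\geqslant1$. For the same reason, a homomorphism to $GL(V)/U(1)$ is determined by its projectivization.

The next fact is well known to experts. We prove it in the Appendix.

\begin{prop}\label{minimal}
Let $r\geqslant5$ be odd and let $\V$ be the $(2,r)$ Virasoro minimal model. Then
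$$h=-\frac{(r-1)(r-3)}{8r},\qquad \ceff=\frac{r-3}{r},$$
and $\log\|\rho(\phi)\|=\log\|\rho_r(\phi)\|+O(1)$ uniformly in $\phi\in\Mod$.
\end{prop}

\subsection{Random Teichm\"uller geodesics}\label{secmodel}

Let $d$ be the Teichm\"uller distance, half the logarithm of the least quasiconformal dilatation. Let $\pi\colon Q\to\T$ be the bundle of holomorphic quadratic differentials of area one with simple zeros, and let $a_t$ be the Teichm\"uller flow. We write $\nu$ for the Masur--Veech probability measure on $\mathcal Q=Q/\Mod$, and also for its lift to $Q$. It is invariant under $a_t$ and under the rotations $\xi\mapsto e^{i\theta}\xi$, and the flow is mixing \cite{Mas1,Ve}. For $\xi\in Q$ put $X_t=\pi(a_t\xi)$, and let $\ell(\xi)$ be the length of the shortest saddle connection.

Let $\Gamma$ be the group by which $\Mod$ acts on $\T$. It is $\Mod$ itself if $g\geqslant3$, and the quotient by the hyperelliptic involution if $g=2$. Fix $X_*\in\T$ with trivial stabilizer in $\Gamma$. For almost every $X$ choose $\phi(X)\in\Gamma$, measurably and equivariantly, so that $\phi(X)X_*$ is a point of the orbit of $X_*$ nearest to $X$. Put
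$$\delta(X)=1+d(X,\Gamma X_*).$$
The functions $\delta\circ\pi$ and $\log\ell$ are $\nu$-integrable \cite{Mas2,MS}.

\begin{dfn}
For $\xi\in\mathcal Q$ and an integer $n\geqslant0$, set $\phi_n(\xi)=\phi(X_0)^{-1}\phi(X_n)$, computed from any lift of $\xi$ to $Q$. If $g=2$, either lift of this element to $\Mod$ may be used.
\end{dfn}

This is the usual way to approximate a geodesic by mapping classes; compare \cite{GMT}. An event whose $\nu$-probability tends to $1$ also has probability tending to $1$ under any absolutely continuous law, so we work with $\nu$. We have
\begin{equation}\label{cocycle}
\phi_{m+n}(\xi)=\phi_m(\xi)\,\phi_n(a_m\xi),\qquad d(X_*,\phi_nX_*)\leqslant n+\delta(X_0)+\delta(X_n).
\end{equation}

Call $L\colon\Mod\to[0,\infty)$ a \emph{length function} if
$$L(\phi\psi)\leqslant L(\phi)+L(\psi)\quad\text{and}\quad L(\phi)\leqslant C\big(1+d(X_*,\phi X_*)\big).$$
For such a function, \eqref{cocycle} and Kingman's subadditive ergodic theorem show that $L(\phi_n)/n$ converges to a constant, almost everywhere and in $L^1(\nu)$. When $g=2$ we apply the theorem to the maximum of $L$ over the two lifts, which differs from $L$ by a bounded amount.

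\section{The lower bound for the Lyapunov exponent}\label{secbound}

This section proves Theorem \ref{bound}, granting three lemmas. We first set up an average that is compatible with the complex structure of $\T$.

Choose a closed ball in $\T$ on which $\phi(X)=1$ and $F(X)\neq0$. Let $U\subset Q$ be the set of differentials over this ball with $\ell\geqslant\epsilon_0$, where $\epsilon_0$ is small enough that $\nu(U)>0$. The set $U$ is compact and invariant under rotations. Write $\E$ for the mean over $U$ with respect to $\nu$. On $U$ we have $\phi_n=\phi(X_n)$.

The image in $\mathcal Q$ of the normalized measure on $U$ has bounded density with respect to $\nu$. Since $\nu$ is invariant,
\begin{equation}\label{tight}
\E\,\delta(X_n)+\E\,|\log\ell(a_n\xi)|=O(1).
\end{equation}
For the same reason, if $L$ is a length function, then $\E L(\phi_n)/n$ converges to the almost sure limit of $L(\phi_n)/n$.

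For $\xi\in Q$, the Beltrami coefficients $z\bar\xi/|\xi|$ with $|z|<1$ define a holomorphic disc in $\T$ centred at $X_0$. The points $\pi(a_n(e^{i\theta}\xi))$ run at constant speed around the circle $|z|=\tanh n$. Hence, for every plurisubharmonic function $u$ on $\T$,
\begin{equation}\label{jensen}
\E\,u(X_n)\geqslant\E\,u(X_0),
\end{equation}
with equality if $u$ is pluriharmonic.

Let $\det'\Delta_X$ be the regularized determinant of the Laplacian of the hyperbolic metric of $X$, and put
$$D(X)=-\log{\det}'\Delta_X .$$
The first lemma shows that $\Lambda(\rho)$ exists. The second controls $F$ near the boundary of moduli space. The third computes the drift of $J-D$.

\begin{lem}\label{length}
The function $\phi\mapsto\log\|\rho(\phi)\|$ is a length function.
\end{lem}

\begin{lem}\label{boundary}
For almost every $X\in\T$, namely wherever $\phi(X)$ is defined,
$$\log\|\widehat F(X)\|\leqslant\log\|\rho(\phi(X))\|+6|h|\,D(X)+C\,\delta(X).$$
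\end{lem}

\begin{lem}\label{drift}
We have $\displaystyle\E\,(J-D)(X_n)=\frac{v_g}{3\pi}\,n+O(1)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{bound}]
We have $\log\|F\|=\log\|\widehat F\|+\frac c4J$ and $6|h|+\frac c4=\frac14\ceff$. So Lemma \ref{boundary} can be rewritten as
\begin{equation}\label{pointwise}
\log\|\rho(\phi(X))\|\geqslant\log\|F(X)\|+6|h|\,(J-D)(X)-\frac{\ceff}{4}J(X)-C\delta(X).
\end{equation}
We evaluate at $X_n$ and take the mean of each term.

The map $F$ is holomorphic, so $\log\|F\|$ is plurisubharmonic. By \eqref{jensen} and the choice of $U$,
$$\E\log\|F(X_n)\|\geqslant\E\log\|F(X_0)\|\geqslant-C .$$

The matrix $(\im\Omega)^{-1}$ is the Gram matrix, for the Hodge inner product, of the $g$ real cohomology classes Poincar\'e dual to the $A$-cycles. A quasiconformal map of dilatation $e^{2n}$ changes squared Hodge norms by a factor of at most $e^{2n}$. Therefore
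$$J(X_n)\leqslant J(X_0)+2gn .$$

Since $\ceff\geqslant0$, these two estimates, Lemma \ref{drift} and \eqref{tight} give
$$\E\log\|\rho(\phi_n)\|\geqslant\Big(\frac{2|h|}{\pi}\,v_g-\frac g2\,\ceff\Big)n-C .$$
By Lemma \ref{length}, the left side divided by $n$ tends to $\Lambda(\rho)$. This proves the first inequality. The second follows from it and Proposition \ref{minimal}.
\end{proof}

\begin{cor}\label{numeric}
For every $g\geqslant2$ and every odd $r\geqslant5$,
$$\frac{4\pi}{r}\Lambda_r\geqslant\frac{(r-3)(r-\frac{17}{5})}{r^2}\,v_g>\frac{(r-3)(r-4)}{r^2}\,v_g .$$
\end{cor}

\begin{proof}
Theorem \ref{bound} gives $\frac{4\pi}{r}\Lambda_r\geqslant\frac{r-3}{r^2}\big(r-1-\frac{2\pi g}{v_g}\big)v_g$, and $\frac{2\pi g}{v_g}=\frac{6g}{5(g-1)}\leqslant\frac{12}{5}$.
\end{proof}

\section{Proofs of the technical lemmas}\label{sectec}

\begin{proof}[Proof of Lemma \ref{length}]
The function is non-negative and subadditive, so only the linear bound needs proof.

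Apply Theorem \ref{cb}(2) to the curve obtained by pinching a pants decomposition $P$. It shows that the Dehn twists about the curves of $P$ act in a common basis by diagonal matrices with entries of modulus one. These twists generate a subgroup of finite index in the stabilizer of $P$. Hence $\|\rho\|$ is bounded on that stabilizer.

The pants graph is connected and has finitely many orbits of vertices and of edges. Let $P_1,\dots,P_k$ represent the orbits of vertices. There is a finite set $E\subset\Mod$ such that
$$\phi^{-1}\phi'\in\mathrm{Stab}(P_i)\,E\,\mathrm{Stab}(P_j)$$
whenever $\phi P_i$ and $\phi'P_j$ are adjacent. Following a shortest path in the pants graph, we get
$$\log\|\rho(\phi)\|\leqslant C\big(1+d_{\mathrm{pants}}(P_1,\phi P_1)\big).$$
The pants graph is equivariantly quasi-isometric to the Weil--Petersson metric \cite{Br}, and that metric is bounded by a constant times $d$ \cite{Li}. The lemma follows.
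\end{proof}

\begin{proof}[Proof of Lemma \ref{boundary}]
Cover $\Mbar$ by finitely many small Kuranishi charts, each relatively compact in a chart where Theorem \ref{cb}(2) holds and where the Hodge line bundle has a frame $\omega_0$. In each chart take the sector where $0<|z_i|$ and $0\leqslant\arg z_i<2\pi$ for all $i$, and fix a lift of it to $\T$. Any $X\in\T$ can be written as $X=\psi X'$, with $\psi\in\Mod$ and $X'$ in one of these lifted sectors. Put
$$T=\sum_i\log\frac1{|z_i(X')|}.$$

Let $\ell_i$ be the hyperbolic length of the curve that is pinched when $z_i=0$. By \cite{Wo2},
\begin{equation}\label{plumb}
\log\frac1{|z_i|}=\frac{2\pi^2}{\ell_i}+O(1).
\end{equation}
The logarithm of a hyperbolic length is $2$-Lipschitz for $d$. So $\log(1/\ell_i)\leqslant C\delta(X)$, and therefore $\log(2+T)\leqslant C\delta(X)$. Wolpert's asymptotic formula for the determinant \cite{Wo1} says that $D(X)$ equals $\frac{\pi^2}{3}\sum_i1/\ell_i$ up to an error $O(1+\sum_i|\log\ell_i|)$. This error includes the logarithms of the small eigenvalues, which are bounded below by a constant times the systole. With \eqref{plumb} we obtain
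\begin{equation}\label{det}
T=6D(X)+O(\delta(X)).
\end{equation}

Next we bound $\widehat F(X')$. In the frame $\omega_0$, the flat coordinates of $\mathbf 1$ are the values on $\mathbf 1$ of the dual flat basis of Theorem \ref{cb}(2). They have the form $z_1^{h_1}\cdots z_k^{h_k}\psi(\mathbf 1)$, with $\psi(\mathbf 1)$ bounded and every $h_i\geqslant h$. Their moduli are thus at most $Ce^{|h|T}$. The entries of the period matrix grow at most logarithmically in the $z_i$, so $C^{-1}\leqslant|\omega_0|^2\leqslant C(2+T)^g$. Since $\widehat F$ is $|\omega_0|^{c/2}$ times this vector of coordinates, up to a scalar of modulus one, \eqref{det} gives
\begin{equation}\label{sector}
\log\|\widehat F(X')\|\leqslant|h|\,T+C\log(2+T)\leqslant6|h|\,D(X)+C\delta(X).
\end{equation}

It remains to compare $\psi$ with $\phi(X)$. In the sector the twisting in the plumbing annuli is bounded. Shortening these annuli maps $X'$ to a surface in a fixed compact subset of $\T$, with dilatation $O(2+T)$. Hence $d(X',X_*)\leqslant C\delta(X)$, and
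$$d(\phi(X)X_*,\psi X_*)\leqslant d(\phi(X)X_*,X)+d(X',X_*)\leqslant C\delta(X).$$
By Lemma \ref{length}, $\log\|\rho(\psi)\|\leqslant\log\|\rho(\phi(X))\|+C\delta(X)$. Finally, \eqref{modular} gives $\|\widehat F(X)\|\leqslant\|\rho(\psi)\|\,\|\widehat F(X')\|$, and we conclude with \eqref{sector}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{drift}]
Let $\det\Delta_{\mathrm{flat}}(\xi)$ be the determinant of the Laplacian of the flat metric $|\xi|$, taken relative to a fixed differential, as in \cite{EKZ}. It is invariant under rotations, so it defines a function on each Teichm\"uller disc. Let $\Delta_{\mathrm{Teich}}$ be the Laplacian of the disc for the metric $d$, which has curvature $-4$. We use two theorems from \cite{EKZ}, stated in Section 3 of that paper and proved in its Sections 5 and 6.

The first is the analytic Riemann--Roch theorem. For a differential with zeros of orders $d_j$ it reads
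$$\Delta_{\mathrm{Teich}}\big(J+\log\det\Delta_{\mathrm{flat}}\big)=\frac16\sum_j\frac{d_j(d_j+4)}{d_j+2}.$$
We have $4g-4$ simple zeros, so the right side is $\frac{10}{9}(g-1)$. The second theorem compares the flat and hyperbolic determinants:
$$\log\det\Delta_{\mathrm{flat}}(\xi)=-D(\pi\xi)+O\big(1+|\log\ell(\xi)|\big).$$

In geodesic polar coordinates the radial part of $\Delta_{\mathrm{Teich}}$ is $\partial_t^2+2\coth(2t)\,\partial_t$, and it sends $\log\cosh t$ to $2$. Thus on the disc of $\xi$ the function
$$J+\log\det\Delta_{\mathrm{flat}}-\tfrac59(g-1)\log\cosh t$$
is harmonic. Take its mean over the circle $t=n$, and then over $\xi\in U$. By the comparison theorem and \eqref{tight},
$$\E\,(J-D)(X_n)=\tfrac59(g-1)\log\cosh n+O(1)=\frac{v_g}{3\pi}\,n+O(1).\qedhere$$
\end{proof}

\section{The volume bound for random $3$-manifolds}\label{secvol}

To pass from Theorem \ref{bound} to Theorem \ref{main} we need three things: an upper bound for the volume, a comparison between $TV_r(M_n)$ and $\|\rho_r(\phi_n)\|$, and hyperbolicity.

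\subsection{The volume}

For a Riemannian metric $m$ on a compact $3$-manifold, with scalar curvature $R$, put
$$I(m)=\int\big(\max(-R,0)/6\big)^{3/2}\,d\mathrm{vol}_m .$$
If $m$ is hyperbolic, then $I(m)$ is its volume.

\begin{lem}\label{yamabe}
Every metric $m$ on a closed orientable $3$-manifold $M$ satisfies $I(m)\geqslant\Vol(M)$.
\end{lem}

\begin{proof}
By Perelman's work, a metric with $R\geqslant-6$ has volume at least $\Vol(M)$; see \cite{AST}. We may assume $\Vol(M)>0$. Then, by scaling, $M$ has no metric with $R\geqslant0$. So the conformal class of $m$ contains a metric $m'$ with $R=-6$, and its Yamabe constant is
$$-6\,\mathrm{vol}(m')^{2/3}\leqslant-6\,\Vol(M)^{2/3}.$$
H\"older's inequality, applied to the Yamabe functional of $m$, shows that the same constant is at least $-6\,I(m)^{2/3}$.
\end{proof}

Let $m_*$ be the hyperbolic metric of $X_*$. For $\phi\in\Mod$, let $W(\phi)$ be the infimum of $I(m)$ over all metrics $m$ on cylinders $\Sigma\times[0,T]$ that equal $m_*+ds^2$ near $s=0$ and $f_*m_*+ds^2$ near $s=T$, for some diffeomorphism $f$ in the class $\phi$. Stacking cylinders shows that $W$ is subadditive. We can glue the two ends of a cylinder together, or cap them with two handlebodies carrying fixed metrics. By Lemma \ref{yamabe}, in both families
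\begin{equation}\label{volW}
\Vol(M_n)\leqslant W(\phi_n)+C .
\end{equation}

Let $V_R(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$ \cite{KS}. We use two of its properties. First, it is Lipschitz in $Y$ for the distance $d$ \cite{Sch,KM}. Second,
\begin{equation}\label{potential}
Y\mapsto V_R(X_*,Y)-3\pi\,(J-D)(Y)\quad\text{is pluriharmonic on }\T .
\end{equation}
Indeed, up to an additive constant $-4V_R$ is the Liouville action $S$. Both $-S/12\pi$ and $J-D=\log(\det'\Delta/\det\im\Omega)$ are potentials for the same multiple of the Weil--Petersson form. For the former this is due to Takhtajan and Teo \cite{TT}, and for the latter it is the local index theorem of Zograf and Takhtajan \cite{ZT}.

\begin{lem}\label{cap}
For all $\phi\in\Mod$ we have $W(\phi)\leqslant V_R(X_*,\phi X_*)+C$.
\end{lem}

\begin{proof}
Let $N$ be the quasi-Fuchsian manifold of the pair $(X_*,\phi X_*)$. By Nehari's theorem, the Schwarzian derivatives of its two projective structures at infinity have supremum norm at most $3/2$. It follows that there is a universal $s_0$ such that the Epstein surfaces of the hyperbolic metrics at infinity, for parameters $s\geqslant s_0$, are convex and foliate the two ends of $N$. On each end the metric is $ds^2+m_s$, where $m_s$ is given by a universal formula in terms of the metric at infinity and the Schwarzian \cite{KS,BBB}.

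After applying $\phi^{-1}$ to the second end, each Schwarzian lies in a fixed ball of a fixed finite-dimensional space of holomorphic quadratic differentials. So the metrics on the two collars $s_0\leqslant s\leqslant s_0+1$ vary in a $C^\infty$-compact family that does not depend on $\phi$.

Let $N_0$ be the compact region between the two surfaces $s=s_0$. By definition, $V_R(X_*,\phi X_*)$ differs from $\mathrm{vol}(N_0)$ by a fixed multiple of the integral of the mean curvature over $\partial N_0$, plus a constant. By compactness, $\mathrm{vol}(N_0)\leqslant V_R(X_*,\phi X_*)+C$.

On each collar, use a fixed cutoff function to interpolate between $m_s$ and the metric at infinity, which is $m_*$ on one end and $f_*m_*$ on the other. The result is a metric as in the definition of $W(\phi)$. It is hyperbolic on $N_0$, and by compactness the collars contribute a bounded amount to $I$.
\end{proof}

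\begin{prop}\label{volume}
Almost surely, $\limsup_n\Vol(M_n)/n\leqslant v_g$.
\end{prop}

\begin{proof}
By Lemma \ref{cap} and the Lipschitz property of $V_R$, the function $W$ is a length function. So $W(\phi_n)/n$ converges almost surely to $\lim\E W(\phi_n)/n$. The same two facts give, on $U$,
$$W(\phi_n)\leqslant V_R(X_*,X_n)+C\delta(X_n).$$
By \eqref{potential}, the equality case of \eqref{jensen} and Lemma \ref{drift},
$$\E\,V_R(X_*,X_n)=3\pi\,\E\,(J-D)(X_n)+O(1)=v_g\,n+O(1).$$
Now apply \eqref{tight} and \eqref{volW}.
\end{proof}

\subsection{From norms to invariants}

In this subsection $r\geqslant5$ is prime and $k=\dim V_r$. Larsen and Wang \cite{LW} proved that a unitary Galois conjugate of $\rho_r$ has dense image in $PSU(k)$; see \cite{DGS} for extensions. Hence the image of $\rho_r$ is Zariski dense in $PGL_k$. In particular, for $g=2$ the hyperelliptic involution acts by a scalar, so $\rho_r$ is a projective representation of $\Gamma$. We fix one matrix $\rho_r(\phi)$ over $K$ for each $\phi\in\Gamma$.

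\begin{prop}\label{entries}
Let $B\in\End(V_r)$ be non-zero and let $\epsilon>0$. There is $\eta>0$ such that, for all large $n$,
$$\nu\Big\{\,|\Tr(B\rho_r(\phi_n))|\geqslant\eta\,\|\rho_r(\phi_n)\|\,\Big\}\geqslant1-\epsilon .$$
\end{prop}

The proof uses two lemmas. The first says that a linear equation is rarely satisfied, as seen in a suitable finite quotient. Strong approximation was applied to these representations earlier, for instance in \cite{MR}.

\begin{lem}\label{sparse}
For every $\epsilon>0$ there is a surjection $p\colon\Gamma\to G$ onto a finite group with the following property. For each finite $S\subset\Gamma$ there is $\eta>0$ such that, for every non-zero linear functional $\alpha$ on $\End(V_r)$, the set
$$E_\alpha=p\big(\{\phi\in S:\ |\alpha(\rho_r(\phi))|\leqslant\eta\|\alpha\|\}\big)$$
has at most $\epsilon|G|$ elements.
\end{lem}

\begin{proof}
The matrices $\rho_r(\phi)$ generate a finitely generated subgroup of $GL_k(K)$, whose commutator subgroup is Zariski dense in $SL_k$. By strong approximation \cite{We}, for all but finitely many primes $\mathfrak l$ of $K$ with prime residue field $\mathbb F_l$, reduction modulo $\mathfrak l$ gives a surjection $p\colon\Gamma\to G$ with $PSL_k(\mathbb F_l)\subset G\subset PGL_k(\mathbb F_l)$.

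Let $\alpha\neq0$ and let $Z$ be the set of $\phi$ with $\alpha(\rho_r(\phi))=0$. The matrices $\rho_r(\phi)$, $\phi\in Z$, span a proper $K$-subspace of the matrix algebra. They are therefore killed by a functional defined over $K$, which we scale to be integral and non-zero modulo $\mathfrak l$. Thus $p(Z)$ lies in a projective hyperplane over $\mathbb F_l$, and has at most $2l^{k^2-2}$ elements. On the other hand $|G|\geqslant C^{-1}l^{k^2-1}$. We choose $l$ so large that $|p(Z)|\leqslant\epsilon|G|$ for every $\alpha$.

Suppose that no $\eta$ works for $S$. Since $S$ is finite, there are a subset $S'\subset S$ with $|p(S')|>\epsilon|G|$ and functionals $\alpha_j$ of norm one that tend to zero on $\rho_r(S')$. A limit of the $\alpha_j$ is non-zero and vanishes on $\rho_r(S')$. This contradicts the previous paragraph.
\end{proof}

The second lemma says that, in a finite quotient, a long piece of the geodesic is nearly independent of what follows it and of what precedes it. For $j\in\Z$ put $\gamma_j(\xi)=\phi_1(a_j\xi)$. This is a stationary sequence, and $\phi_n=\gamma_0\cdots\gamma_{n-1}$.

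\begin{lem}\label{forget}
Let $p\colon\Gamma\to G$ be a surjection onto a finite group. The conditional law of $p(\gamma_0\cdots\gamma_{s-1})$ given $(\gamma_j)_{j\geqslant s}$ tends to the uniform law as $s\to\infty$, in the sense that the expected total variation distance tends to zero. The same holds given $(\gamma_j)_{j<0}$.
\end{lem}

\begin{proof}
Consider the flow on the finite cover $\mathcal Q_G=Q/\ker p$. As $Q$ is connected, Masur's Hopf argument \cite{Mas1} shows that this flow is ergodic. It is part of an $SL_2(\mathbb R)$-action, so it is mixing by the Howe--Moore theorem. The flow on $\mathcal Q$ has the Kolmogorov property \cite{Ve}, and this property passes to weakly mixing finite group extensions \cite{Th}. So $a_1$ is a Kolmogorov automorphism of $\mathcal Q_G$.

On $\mathcal Q_G$ the variables $x_j=p(\phi(X_j))$ are well defined. They are uniformly distributed and satisfy $x_{j+1}=x_j\,p(\gamma_j)$. By \eqref{cocycle}, $d(X_*,\gamma_0X_*)$ is integrable, and the orbit of $X_*$ grows at most exponentially \cite{ABEM}. Hence the partition defined by $(x_0,\gamma_0)$ has finite entropy. By the Rokhlin--Sinai theorem, the $\sigma$-algebras
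$$\mathcal F_s=\sigma(x_j,\gamma_j:\ j\geqslant s)$$
have trivial intersection. The reverse martingale theorem then shows that the conditional law of $x_0$ given $\mathcal F_s$ tends to the uniform law.

Now $p(\gamma_0\cdots\gamma_{s-1})=x_0^{-1}x_s$ and $x_s$ is $\mathcal F_s$-measurable. So the same convergence holds for $p(\gamma_0\cdots\gamma_{s-1})$. It persists when we condition on the smaller $\sigma$-algebra generated by $(\gamma_j)_{j\geqslant s}$. The second assertion follows in the same way from $a_{-1}$, which is also a Kolmogorov automorphism, and from stationarity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entries}]
We prove the statement with $6\epsilon$ in place of $\epsilon$. Take $p$ from Lemma \ref{sparse}. Choose $s$ so that both expected distances in Lemma \ref{forget} are at most $\epsilon$. Choose a finite set $S$ with $\nu\{\phi_s\notin S\}\leqslant\epsilon$. Let $\eta$ be given by Lemma \ref{sparse}, and put $C_0=\max_S\|\rho_r\|$. Let $n>s$.

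Put $P=\rho_r(\gamma_s\cdots\gamma_{n-1})$ and $\alpha(Y)=\Tr(BYP)$. This functional is non-zero, it depends only on $(\gamma_j)_{j\geqslant s}$, and $\|\alpha\|\geqslant\|PB\|$. Since $|E_\alpha|\leqslant\epsilon|G|$, the probability that $p(\phi_s)\in E_\alpha$ is at most $2\epsilon$. Outside an event of probability $3\epsilon$, we therefore have $\phi_s\in S$ and
\begin{equation}\label{left}
|\Tr(B\rho_r(\phi_n))|=|\alpha(\rho_r(\phi_s))|\geqslant\eta\|PB\|\geqslant\frac{\eta}{C_0}\|\rho_r(\phi_n)B\| .
\end{equation}

Now put $P'=\rho_r(\gamma_0\cdots\gamma_{n-s-1})$ and $\psi=\gamma_{n-s}\cdots\gamma_{n-1}$. Choose a unit vector $u$ with $\|Bu\|=\|B\|$. Choose a unit covector $w$, depending only on $P'$, with $\|w\circ P'\|=\|P'\|$. The functional $\beta(Y)=w(P'YBu)$ has norm $\|P'\|\,\|B\|$ and depends only on $(\gamma_j)_{j<n-s}$. By stationarity and the second assertion of Lemma \ref{forget}, outside an event of probability $3\epsilon$ we have $\psi\in S$ and
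\begin{equation}\label{right}
\|\rho_r(\phi_n)B\|\geqslant|\beta(\rho_r(\psi))|\geqslant\eta\|P'\|\,\|B\|\geqslant\frac{\eta\|B\|}{C_0}\|\rho_r(\phi_n)\| .
\end{equation}
The constants in \eqref{left} and \eqref{right} do not depend on $n$, so together they prove the proposition.
\end{proof}

\subsection{Hyperbolicity and the proof of the main theorem}

The following argument is that of Maher \cite{Ma}, with mixing in place of the independence of a random walk.

\begin{prop}\label{hyp}
With probability tending to $1$, the class $\phi_n$ is pseudo-Anosov and $M_n$ is hyperbolic.
\end{prop}

\begin{proof}
Let $\sigma$ be the map from $\T$ to the curve complex that picks a shortest curve, and put $o=\sigma(X_*)$. The curve complex is Gromov hyperbolic, and $\sigma$ is coarsely Lipschitz \cite{MM}. Lift $\xi\in\mathcal Q$ so that $\phi(X_0)=1$. Almost surely both foliations of $\xi$ are uniquely ergodic \cite{Mas1}, and $\sigma(X_t)$ converges as $t\to\pm\infty$ to the corresponding boundary points $b^\pm(\xi)$ \cite{MM,Kl}.

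The laws of $b^\pm$ are absolutely continuous with respect to the Lebesgue class on projective measured laminations. So they have no atoms. They also give no mass to the limit set of the set $\mathcal D$ of curves that bound discs in $H$ \cite{Ke,Ga}.

The distance from $\phi_no$ to $\sigma(X_n)$ is $O(\delta(X_n))$, which is bounded in probability. Hence the Gromov product at $o$ of $\phi_no$ with $b^+(\xi)$ tends to infinity in probability. By stationarity, so does that of $\phi_n^{-1}o$ with $b^-(a_n\xi)$. By mixing, $b^+(\xi)$ and $b^-(a_n\xi)$ are asymptotically independent. It follows that the Gromov products
$$(\phi_no\cdot\phi_n^{-1}o)_o\qquad\text{and}\qquad\sup_{x\in\mathcal D}(\phi_n^{\pm1}o\cdot x)_o$$
are bounded in probability, while the distance from $o$ to $\phi_no$ tends to infinity.

The first bound shows that, with probability tending to $1$, $\phi_n$ is loxodromic and hence pseudo-Anosov. Its mapping torus is then hyperbolic by Thurston's theorem. The second bound shows that the distance between $\mathcal D$ and $\phi_n\mathcal D$ tends to infinity in probability. A Heegaard splitting of distance at least $3$ is hyperbolic, by \cite{He} and geometrization.
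\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We always have $|\Tr(B\rho_r(\phi_n))|\leqslant C\|\rho_r(\phi_n)\|$. So by \eqref{tv} and Proposition \ref{entries}, the difference
$$\log TV_r(M_n)-2\log\|\rho_r(\phi_n)\|$$
is bounded in probability. Therefore $\frac1n\log TV_r(M_n)\to2\Lambda_r$ in probability. Corollary \ref{numeric} gives the stated bound for $\Lambda_r$, and Proposition \ref{volume} gives the bound for the volume.

The inequality in Corollary \ref{numeric} is strict, so we can choose $\epsilon>0$ with
$$\frac{2\pi}{r}(2\Lambda_r-\epsilon)\geqslant\frac{(r-3)(r-4)}{r^2}(v_g+\epsilon).$$
With probability tending to $1$ we have $\log TV_r(M_n)\geqslant(2\Lambda_r-\epsilon)n$ and $\Vol(M_n)\leqslant(v_g+\epsilon)n$, and $M_n$ is hyperbolic by Proposition \ref{hyp}. The theorem follows.
\end{proof}

\section{Applications}\label{secapp}

\subsection{Many levels at once}

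Theorem \ref{main} can be applied to finitely many levels simultaneously. Letting their number grow slowly with $n$, and using $(r-3)(r-4)\geqslant r^2-7r$, gives the following.

\begin{cor}
For each $g\geqslant2$ there is a function $R(n)\to\infty$ such that, with probability tending to $1$,
$$\frac{2\pi}{r}\log TV_r(M_n)\geqslant\Big(1-\frac7r\Big)\Vol(M_n)\qquad\text{for all primes }5\leqslant r\leqslant R(n).$$
\end{cor}

\subsection{Eigenvalues of pseudo-Anosov classes}

At a fixed prime level, one already expects typical classes to have infinite order because the image of $\rho_r$ is Zariski dense. The content of Corollary \ref{amu} is the size of the eigenvalue.

\begin{proof}[Proof of Corollary \ref{amu}]
By Proposition \ref{hyp} we may assume that $\phi_n$ is pseudo-Anosov. The logarithm of its dilatation is its translation length on $\T$. By \eqref{cocycle} this is at most $n+\delta(X_0)+\delta(X_n)$, and the last two terms are bounded in probability.

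The spectral radius of $\rho_r(\phi_n)$ is at least $|\Tr\rho_r(\phi_n)|/\dim V_r$. By Proposition \ref{entries}, the logarithm of this quantity divided by $n$ tends to $\Lambda_r$ in probability. Finally, Corollary \ref{numeric} gives $\Lambda_r>\frac{5(g-1)(r-3)(r-4)}{12r}$.
\end{proof}

\subsection{Higher rank}

Let $p,p'\geqslant N\geqslant2$ be coprime integers. The principal $W$-algebra minimal model $W_N(p,p')$ is strongly rational \cite{Ar}, with
$$c=(N-1)\Big(1-\frac{N(N+1)(p-p')^2}{pp'}\Big),\qquad\ceff=(N-1)\Big(1-\frac{N(N+1)}{pp'}\Big).$$
Substituting $24|h|=\ceff-c$ in Theorem \ref{bound} gives the next result.

\begin{cor}
The representation $\rho$ of $\Mod$ associated with $W_N(p,p')$ satisfies
$$\Lambda(\rho)\geqslant\frac{N^3-N}{6}\cdot\frac{(p-p')^2-1}{2\pi pp'}\,v_g-\frac{(N-1)g}{2}.$$
\end{cor}

The factor $\frac{N^3-N}{6}$ is the one by which the volume of a hyperbolic manifold is multiplied when its holonomy is composed with the irreducible representation of dimension $N$. It is the factor that one expects in a volume conjecture for $SU(N)$.

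The sub-mean value inequality gives only lower bounds. For the $SO(3)$ theory, the estimate for quantum $6j$-symbols in \cite{BDKY} bounds the norm of each elementary change of pants basis by $e^{O(r)}$. The proof of Lemma \ref{length} then gives $\Lambda_r=O(r)$, so the order of growth in Theorem \ref{bound} is correct. We have not proved that the leading constant is optimal.

\begin{que}
Does $\frac{4\pi}{r}\Lambda_r$ converge to $v_g$ as $r\to\infty$?
\end{que}

\appendix
\section{Appendix}

The category in Theorem \ref{cb}(3) is constructed from coinvariants, and \cite{DW} does not identify it with the category of Huang and Lepowsky. We therefore recognize it from its fusion rules and twists alone.

\begin{proof}[Proof of Proposition \ref{minimal}]
The $(2,r)$ minimal model is the simple Virasoro vertex operator algebra of central charge $c=1-3(r-2)^2/r$, and it is strongly rational. By \cite{Wa}, its simple modules are $L_0,\dots,L_{r-2}$, subject only to the identifications $L_j\cong L_{r-2-j}$. Their conformal weights are
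$$h_j=\frac{(r-2-2j)^2-(r-2)^2}{8r}=\frac{j(j+2)}{2r}-\frac j2 ,$$
and $L_1\otimes L_j\cong L_{j-1}\oplus L_{j+1}$ for $0<j<r-2$. The least weight occurs when $|r-2-2j|=1$. This gives the stated values of $h$ and $\ceff$.

Let $\mathcal C$ be the modular category of Theorem \ref{cb}(3), and let $\varepsilon$ be the sign representation of $\Z/2$. The simple objects of the braided category $\mathcal C\boxtimes\mathrm{Rep}(\Z/2)$ are the $L_j\boxtimes\varepsilon^j$ for $0\leqslant j\leqslant r-2$. They satisfy the fusion rules of $SU(2)$ at level $r-2$. By the classification of braided categories with these fusion rules \cite{FK,EM}, this category is the Temperley--Lieb--Jones category for some Kauffman variable $A'$ such that $A'^4$ is a primitive $r$-th root of unity. Its even part is $\mathcal C$, and the color $2$ corresponds to $L_2$.

The even part depends only on $A'^4$. It has no non-trivial grading, so its ribbon structure is unique. Comparing the twists of the color $2$ gives
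$$A'^8=e^{2\pi ih_2}=e^{8\pi i/r}=A^8 .$$
Since $r$ is odd, $A'^4=A^4$. Hence $\mathcal C$ is the $SO(3)$ category at $A=e^{\frac{\pi i}{r}}$.

By Theorem \ref{cb}(3), $\rho$ is projectively equivalent to $\rho_r$, or, according to the conventions for orientation and duality, to its dual or its complex conjugate. The invariant Hermitian form identifies the dual of $\rho_r$ with its complex conjugate. Both $\rho$ and $\rho_r$ have determinants of modulus one. In every case, therefore, $\|\rho(\phi)\|$ and $\|\rho_r(\phi)\|$ agree up to a bounded factor.
\end{proof}

\end{document}
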